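\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\allowdisplaybreaks

\theoremstyle{plain}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Proposition}[Theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[Theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cZ}{\mathcal{Z}}
\DeclareMathOperator{\Ord}{Ord}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\dv}{div}

\title[Branch loci of harmonic maps into CAT(0) spaces]{Rectifiability and Minkowski bounds for the branch loci of harmonic maps into CAT(0) spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
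For a nonconstant harmonic map from an $n$-dimensional Riemannian manifold into an arbitrary complete CAT(0) space, this article shows that the points of order greater than $1$ form a countably $(n-2)$-rectifiable set, and that the points of order at least $1+\epsilon$ have locally finite Minkowski content, with a bound polynomial in $1/\epsilon$. It also shows that the energy density vanishes only on a set of Hausdorff dimension at most $n-2$.
\end{abstract}

\maketitle

\section{Introduction}
\subsection{Background}
Gromov and Schoen \cite{GS} introduced harmonic maps into singular spaces of non-positive curvature in order to prove $p$-adic superrigidity. Korevaar and Schoen \cite{KS} and Jost \cite{Jost} extended the theory to arbitrary CAT(0) targets. Such a map is locally Lipschitz, and at each point it has an order, which is at least $1$. The points of order greater than $1$ generalize the critical points of harmonic functions and the branch points of holomorphic maps. The rigidity applications require the singular set of the map to be small, and the proofs of this begin with the points of order greater than $1$. Bounds on the Hausdorff dimension were obtained for locally finite Euclidean buildings \cite{GS}, $\R$-trees \cite{Sun}, DM-complexes \cite{DM16}, the Weil--Petersson completion of Teichm\"uller space \cite{DM21}, and general Euclidean buildings \cite{BDM}.

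Finer information comes from combining the pinching of Almgren's frequency function with the Reifenberg theorem of Naber and Valtorta \cite{NV}. De Lellis, Marchese, Spadaro and Valtorta \cite{DMSV} did this for Dir-minimizing $Q$-valued functions, and Zhang \cite{Zhang} did it for the zero loci of $\mathbb{Z}/2$ harmonic spinors. For harmonic maps, rectifiability was proved by Alper \cite{Alper} in the setting of optimal partitions, by Dees \cite{Dees} and Breiner and Dees \cite{BD} for locally finite buildings, and recently by Stoner and Sun \cite{SS} for locally finite DM-complexes. These targets have local conical models, and the points under study are sent to the vertex of a cone. A general CAT(0) space has no such model, and the order may take values arbitrarily close to $1$. As far as the author knows, neither rectifiability nor a measure bound has been established in that generality.

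This article proves both. The idea is to run the scheme of \cite{Zhang} on the function $|\nabla u|$ instead of the map $u$. It turns out that $|\nabla u|$ satisfies the same frequency identities as the norm of a $\mathbb{Z}/2$ harmonic spinor, and these identities do not refer to any point of the target.

\subsection{Statement of results}
Let $(M,g)$ be a connected smooth Riemannian manifold of dimension $n\ge2$, and let $(X,d)$ be a complete CAT(0) space. It need not be locally compact or finite dimensional. A map $u:M\to X$ is called harmonic if it minimizes the energy of \cite{KS} in a neighborhood of every point. Write $e=|\nabla u|^2$ for the energy density and $B^M_x(r)$ for a geodesic ball, and set
$$
E(x,r)=\int_{B^M_x(r)}e,\qquad F(x,r)=\int_{\partial B^M_x(r)}d^2(u,u(x)).
$$

\begin{Definition}
Let $u$ be a nonconstant harmonic map. Its order at $x$ is
$$\Ord(x)=\lim_{r\to0}\frac{rE(x,r)}{F(x,r)}.$$
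Its branch locus is $Z=\{\Ord>1\}$, and $Z_\epsilon=\{\Ord\ge1+\epsilon\}$. Its critical set is the set of points $x$ where $\liminf_{r\to0}r^{-n}E(x,r)=0$.
\end{Definition}

The model result for polyhedral targets is the following.

\begin{Theorem}[Gromov--Schoen \cite{GS}, Dees \cite{Dees}]
If $X$ is a locally finite Euclidean building, then the set of points that have no neighborhood mapped into an apartment has Hausdorff dimension at most $n-2$ and is countably $(n-2)$-rectifiable.
\end{Theorem}

Both statements are proved by splitting off Euclidean factors and studying points of order greater than $1$. The main theorem treats those points for every target.

\begin{Theorem}\label{thm: main}
Let $u:M\to X$ be a nonconstant harmonic map into a complete CAT(0) space. Then $Z$ is countably $(n-2)$-rectifiable. Moreover, for every compact $A\subset M$ there are positive constants $C,\alpha,r_0$, depending on $A$ and $u$, such that for all $\epsilon\in(0,1]$ and $r\le r_0$,
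$$
\Vol\big(\{x:\dist(x,A\cap Z_\epsilon)<r\}\big)\le C\,\epsilon^{-\alpha}\,r^2 .
$$
\end{Theorem}

In particular $\int_A(\Ord-1)^{\alpha+1}\,d\mathcal H^{n-2}<\infty$. The critical set contains $Z$, and it may also contain points of order $1$. The polynomial dependence on $\epsilon$ allows one to control these points as well.

\begin{Theorem}\label{thm: critical}
The critical set of a nonconstant harmonic map into a complete CAT(0) space has Hausdorff dimension at most $n-2$.
\end{Theorem}

\begin{remark}
One cannot replace $Z_\epsilon$ by $Z$ in the volume bound. Take distinct points $a_i$ in the unit disc and numbers $\epsilon_i>0$ with finite sum. The metric $\prod_i|z-a_i|^{2\epsilon_i}|dz|^2$ on $\mathbb C$ is complete and CAT(0) \cite{Resh}. The identity map from the Euclidean plane is conformal and harmonic, and has order $1+\epsilon_i$ at $a_i$. So $Z$ can be dense in an open set, and the exponent $\alpha$ cannot in general be smaller than $1$. The proof below does not determine the best exponent. It also says nothing about those singular points of maps into particular targets at which the energy density is positive.
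\end{remark}

Section \ref{s: tensor} shows that the Laplacian of the pull-back tensor is a stationary matrix valued measure which dominates $\nabla|\nabla u|\otimes\nabla|\nabla u|$. Scalar Bochner inequalities for CAT(0) targets are due to Freidin \cite{Freidin} and to Zhang, Zhong and Zhu \cite{ZZZ}, but the matrix form is needed here. Sections \ref{s: smoothed} and \ref{s: compare} deduce a monotone frequency for $|\nabla u|$. Sections \ref{s: pinching} to \ref{s: spines} follow the plan of \cite{DMSV,Zhang}, with explicit inequalities in place of compactness arguments, because the constants must stay uniform as the frequency tends to zero. Section \ref{s: cover} contains the covering argument.

\section{The Laplacian of the pull-back tensor}\label{s: tensor}
The notation $B_x(r)$ is used for open Euclidean balls, and $B(r)=B_0(r)$. In this section the domain is a Euclidean ball $\Omega$.

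We use the following facts from \cite{KS}. Every $W^{1,2}$ map $\Omega\to X$ has the same trace as an energy minimizer, and minimizers are locally Lipschitz. A locally Lipschitz map $u$ has a pull-back tensor $\pi$. This is a locally bounded field of non-negative symmetric matrices such that, for each $v\in\R^n$ and almost every $y$,
$$
\pi(v,v)(y)=|\partial_vu|^2(y):=\lim_{h\to0}h^{-2}d^2(u(y+hv),u(y)).
$$
The energy density is $e=\tr\pi$, and we write $f=\sqrt e$. If $u$ is a minimizer, then variations of the domain give
\begin{equation}\label{e: stationary}
\dv(2\pi-e\,\mathrm{Id})=0 .
\end{equation}

\begin{Lemma}\label{l: two maps}
If $u_0,u_1:\Omega\to X$ are minimizers, then in the sense of distributions
$$\Delta d^2(u_0,u_1)\ge 2(f_0-f_1)^2.$$
\end{Lemma}

\begin{proof}
Let $\zeta\in C_c^\infty(\Omega)$ with $0\le\zeta\le1$. Let $u_\zeta(y)$ be the point at the fraction $\zeta(y)$ of the geodesic from $u_0(y)$ to $u_1(y)$. This map is locally Lipschitz. Put $h=d(u_0,u_1)$. For two points $y,y'$, write $s=\zeta(y)$, $t=\zeta(y')$, $p=h(y)$, $q=h(y')$, and
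\begin{align*}
a&=d(u_0(y),u_0(y')),& b&=d(u_1(y),u_1(y')),\\
\ell_1&=d(u_0(y),u_1(y')),&\ell_2&=d(u_1(y),u_0(y')).
\end{align*}
Applying the CAT(0) inequality along both geodesics gives
\begin{multline*}
d^2(u_\zeta(y),u_\zeta(y'))\le(1-s)(1-t)a^2+st\,b^2+(1-s)t\,\ell_1^2+s(1-t)\ell_2^2\\-s(1-s)p^2-t(1-t)q^2 .
\end{multline*}
Add the same inequality for $1-\zeta$, and use Reshetnyak's quadrilateral inequality $\ell_1^2+\ell_2^2\le p^2+q^2+2ab$ \cite[Section 2.1]{KS}. The result is
\begin{multline*}
d^2(u_\zeta(y),u_\zeta(y'))+d^2(u_{1-\zeta}(y),u_{1-\zeta}(y'))\\
\le a^2+b^2-(s+t-2st)(a-b)^2-(t-s)\big[(1-2t)q^2-(1-2s)p^2\big].
\end{multline*}
Divide by $|y-y'|^2$, let $y'\to y$ along the $i$-th coordinate direction, and sum over $i$. Since $\sum_i(|\partial_iu_0|-|\partial_iu_1|)^2\ge(f_0-f_1)^2$, almost everywhere
$$
e(u_\zeta)+e(u_{1-\zeta})\le e(u_0)+e(u_1)-2\zeta(1-\zeta)(f_0-f_1)^2-\nabla\zeta\cdot\nabla\big[(1-2\zeta)h^2\big].
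$$
Outside the support of $\zeta$ one has $u_\zeta=u_0$ and $u_{1-\zeta}=u_1$. By minimality, the last two terms together have non-negative integral. Replace $\zeta$ by $\lambda\zeta$, divide by $\lambda$, and let $\lambda\to0$. This gives $\int h^2\Delta\zeta\ge2\int\zeta(f_0-f_1)^2$.
\end{proof}

\begin{Proposition}\label{p: bochner}
Let $u$ be a minimizer. Then $f\in W^{1,2}_{loc}$, the distribution $\sigma=\frac12\Delta\pi$ is a matrix valued Radon measure, and
$$\tau=\sigma-\nabla f\otimes\nabla f\,dy$$
is non-negative. Moreover, with $|\sigma|=\tr\sigma$,
\begin{equation}\label{e: sigma stationary}
|\sigma|=\tfrac12\Delta f^2,\qquad \dv(2\sigma-|\sigma|\,\mathrm{Id})=0 .
\end{equation}
\end{Proposition}

\begin{proof}
Apply lemma \ref{l: two maps} to $u$ and $u(\cdot+hv)$ on a smaller ball, and divide by $h^2$. By dominated convergence, for every test function $\zeta\ge0$,
$$
\limsup_{h\to0}\,2\int\zeta\,\Big(\frac{f(y+hv)-f(y)}{h}\Big)^2dy\le\int\pi(v,v)\,\Delta\zeta .
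$$
Hence $\partial_vf\in L^2_{loc}$ and $\sigma(v,v)\ge(\partial_vf)^2$. Thus each $\sigma(v,v)$ is a measure, and so is each entry of $\sigma$ by polarization. The second identity in \eqref{e: sigma stationary} is the Laplacian of \eqref{e: stationary}.
\end{proof}

For a linear hyperplane $V$ and a symmetric matrix $S$, let $S_V$ be the trace of the restriction of $S$ to $V$.

\begin{Lemma}\label{l: double div}
Let $S$ be either $\pi\,dy$ or $\sigma$. For every hyperplane $V$ and $\varphi\in C_c^\infty(\Omega)$,
$$\Big|\int\Delta\varphi\;d(\tr S)\Big|\le C(n)\int|\nabla^2\varphi|\,dS_V .$$
\end{Lemma}

\begin{proof}
Choose coordinates with $V=\{y_n=0\}$, and let $i,j$ run from $1$ to $n-1$. Put $s=\tr S$. In both cases $\nabla s=2\dv S$, so
$$
\partial_n^2s=2\partial_n^2S_{nn}+2\sum_j\partial_n\partial_jS_{nj},\qquad
\sum_i\partial_i^2s=2\sum_i\partial_i\partial_nS_{in}+2\sum_{i,j}\partial_i\partial_jS_{ij}.
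$$
Subtracting and using $S_{nn}=s-S_V$ gives $\Delta s=2\partial_n^2S_V+2\sum_{i,j}\partial_i\partial_jS_{ij}$. Since $S$ is non-negative, $|S_{ij}|\le S_V$.
\end{proof}

\section{Frequency functions}
Let $u:M\to X$ be nonconstant and harmonic, and let $A\subset M$ be compact. We recall some results of \cite{GS}. By the Sobolev theory of \cite{KS} they hold for all CAT(0) targets; see also \cite{DM21}. The map is not constant on any open set, and $\Ord\ge1$. For $x\in A$ and almost every small $r$, with $\rho=\dist(x,\cdot)$ and with integrals taken over $\partial B^M_x(r)$,
\begin{align*}
r\partial_rE&=(n-2)E+2r\int|\partial_\rho u|^2+O(r^2E),\\
r\partial_rF&=(n-1)F+r\int\partial_\rho d^2(u,u(x))+O(r^2F),\\
2E&\le\int\partial_\rho d^2(u,u(x)).
\end{align*}

\begin{Lemma}\label{l: doubling}
There are $C,r_0>0$ such that $0<E(x,2r)\le CE(x,r)$ for $x\in A$ and $r\le r_0$. For every $\lambda>0$,
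$$\lim_{r\to0}E(x,\lambda r)/E(x,r)=\lambda^{n-2+2\Ord(x)}.$$
\end{Lemma}

\begin{proof}
Let $N_0=rE/F$ and $a=rF^{-1}\int\partial_\rho d^2(u,u(x))$, so that $a\ge2N_0$. By Cauchy's inequality, $2rE^{-1}\int|\partial_\rho u|^2\ge a^2/(2N_0)$. Therefore
$$
r\partial_r\log N_0\ge\frac{a^2}{2N_0}-a-Cr^2\ge a-2N_0-Cr^2 .
$$
So $\tilde N_0=\exp(Cr^2)N_0$ is non-decreasing. It is at least $1$, and it is bounded above uniformly on $A$ by continuity at a fixed radius. Since $r\partial_r\log E=n-2+a+r\partial_r\log N_0+O(r^2)$, we get
$$
\big|r\partial_r\log E-(n-2+2N_0)\big|\le2r\partial_r\log\tilde N_0+Cr^2 .
$$
Both statements follow by integration.
\end{proof}

The lemma shows that $\log(r^{-n}E(x,r))/\log r$ tends to $2\Ord(x)-2$. Hence composing $u$ with the projection $M\times\R\to M$, which gives a harmonic map, replaces $Z_\epsilon$ and the critical set by their products with $\R$. So it suffices to prove the theorems for $n\ge3$. From now on $n\ge3$ and $k=n-2$.

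\section{Smoothed frequency functions}\label{s: smoothed}
Fix a smooth non-increasing function $\psi$ on $[0,\infty)$ with $\psi=1$ on $[0,1/2]$ and $\psi=0$ on $[1,\infty)$.

\begin{Definition}
For $x\in M$ and small $r$, define
$$
H(x,r)=r^{-n}\int e(y)\,\psi\Big(\frac{\dist(x,y)}{r}\Big)dy,\qquad N(x,r)=\frac{r\partial_rH(x,r)}{2H(x,r)} .
$$
\end{Definition}

With $\chi(s)=-\frac12(n\psi(s)+s\psi'(s))$, one has
\begin{equation}\label{e: N as quotient}
N(x,r)=\frac{\int e\,\chi(\dist(x,\cdot)/r)}{\int e\,\psi(\dist(x,\cdot)/r)}=\frac{\int_{1/2}^1\chi'(\lambda)E(x,\lambda r)\,d\lambda}{\int_{1/2}^1\psi'(\lambda)E(x,\lambda r)\,d\lambda}.
\end{equation}
If $E(x,\lambda r)$ is replaced by $\lambda^m$, the last quotient equals $(m-n)/2$. So lemma \ref{l: doubling} shows that $N$ is locally bounded and that
\begin{equation}\label{e: limit of N}
\lim_{r\to0}N(x,r)=\Ord(x)-1 .
\end{equation}

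For the rest of this section $u$ is a minimizer on a Euclidean ball. Let $\Psi(s)=\int_s^\infty\lambda\psi(\lambda)\,d\lambda$. Write $Y=y-x$, $\psi_r=r^{-n}\psi(|Y|/r)$ and $\Psi_r=r^{-n}\Psi(|Y|/r)$, so that $\nabla\Psi_r=-r^{-2}\psi_rY$. Define
$$D(x,r)=r^2\int\Psi_r\,d|\sigma| .$$
Notice that $\Psi$ is bounded below by a positive constant on $[0,1/2]$.

\begin{Proposition}\label{p: identities}
The functions $H$ and $D$ are smooth, and for $v\in\R^n$,
\begin{align*}
r\partial_rH&=2D=2\int f\,(Y\cdot\nabla f)\,\psi_r, & \partial_vH&=2\int f\,\partial_vf\,\psi_r,\\
r\partial_rD&=2\int\psi_r\,\sigma(Y,Y), & \partial_vD&=2\int\psi_r\,\sigma(v,Y).
\end{align*}
\end{Proposition}

\begin{proof}
Smoothness holds because the kernels are smooth. Differentiate $H=\int e(x+rz)\psi(|z|)\,dz$. This gives the formula for $\partial_vH$, and
$$r\partial_rH=\int(Y\cdot\nabla e)\psi_r=-r^2\int\nabla e\cdot\nabla\Psi_r=2D.$$
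Direct differentiation gives $r\partial_rD=(2-n)D+\int|Y|^2\psi_r\,d|\sigma|$. Testing \eqref{e: sigma stationary} with the vector field $r^2\Psi_rY$ shows that this equals $2\int\psi_r\sigma(Y,Y)$. Testing with $r^2\Psi_rv$ gives the formula for $\partial_vD$.
\end{proof}

For a Borel set $S$, a continuous vector field $\xi$ and a number $a$, define
$$
\|(\xi,a)\|_S^2=\int_S\tau(\xi,\xi)+\int_S(\xi\cdot\nabla f-af)^2\,dy .
$$
By proposition \ref{p: bochner} this is a seminorm in $(\xi,a)$. One has $\|(\xi,0)\|_S^2=\int_S\sigma(\xi,\xi)$ and $\|(0,a)\|_S=|a|\,\|f\|_{L^2(S)}$.

\begin{Corollary}\label{c: monotone}
Wherever $H>0$, one has $N=D/H\ge0$ and
\begin{align}
r\partial_rN&=\frac2H\Big[\int\psi_r\,\tau(Y,Y)+\int\psi_r\,(Y\cdot\nabla f-Nf)^2\Big],\label{e: r der}\\
\partial_vN&=\frac2H\Big[\int\psi_r\,\sigma(v,Y)-N\int\psi_r\,f\,\partial_vf\Big].\label{e: v der}
\end{align}
In particular $N(x,r)$ is non-decreasing in $r$.
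\end{Corollary}

\begin{proof}
The bracket in \eqref{e: r der} expands to $\int\psi_r\sigma(Y,Y)-2ND+N^2H$, which equals $\int\psi_r\sigma(Y,Y)-ND$. Both formulas now follow from the quotient rule.
\end{proof}

\section{Comparison with Euclidean domains}\label{s: compare}

\begin{Definition}
A minimizer on $B(32)\subset\R^n$ is called $\Lambda$-normalized if $\int_{B(32)}e\le\Lambda$ and $H(x,1)\ge1$ for all $x\in B(1)$.
\end{Definition}

Let a $\Lambda$-normalized map be given, and let $x\in B(1)$. For $1\le t\le16$ one has $1\le H(x,t)\le C$, and $N(x,t)\le C$ by \eqref{e: N as quotient}. Here $C=C(n,\Lambda)$. Corollary \ref{c: monotone} then gives
\begin{equation}\label{e: normalized}
N(x,t)\le C,\qquad H(x,2t)\le CH(x,t),\qquad H(x,t)\ge t^{C}\qquad\text{for }t\le1 .
\end{equation}
Since $e$ is subharmonic, also $e\le C$ on $B(2)$.

Now return to $M$. Fix a coordinate chart in which the eigenvalues of $g$ lie in $[1/4,4]$, and let $\cZ$ be a closed coordinate ball in it. Quantities with a bar will refer to a map $\bar u$ on a Euclidean domain.

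\begin{Proposition}\label{p: compare}
There are $R,\Lambda,C>0$ with the following property. For $x\in\cZ$ and $r\le R$, there exist an affine map $T$ with $Tx=0$ and $\frac1{4r}|y-y'|\le|Ty-Ty'|\le\frac1r|y-y'|$, and a $\Lambda$-normalized map $\bar u$, such that
$$
|N(y,2rt)-\bar N(Ty,t)|\le Cr^{1/2}(1+t^{-C})\qquad\text{for }y\in B_x(r),\ 0<t\le16 .
$$
\end{Proposition}

\begin{proof}
Choose $T$ so that it takes the constant metric $g(x)/(2r)^2$ to the Euclidean metric, and use it to regard $u$ as a map on $B(200)$. There the metric $g/(2r)^2$ differs from the Euclidean metric by $O(r)$. Let $\bar u$ be the Euclidean minimizer on $B(32)$ with the same trace as $u$. Let $f$ and $\bar f$ be the Euclidean gradient norms of $u$ and $\bar u$, and let $\mathcal E=\int_{B(32)}f^2$. The two minimizing properties give $\int\bar f^2\le\mathcal E\le(1+Cr)\int\bar f^2$.

The distance function of $X$ is convex, so the midpoint map of $u$ and $\bar u$ has gradient norm at most $(f+\bar f)/2$. It is a competitor for $\bar u$. Hence $\int(f-\bar f)^2\le2\int(f^2-\bar f^2)\le Cr\mathcal E$, and
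$$\int_{B(32)}|f^2-\bar f^2|\le Cr^{1/2}\mathcal E .$$
Distances, volumes and energy densities for the two metrics agree up to factors $1+O(r)$. Consider the first quotient in \eqref{e: N as quotient}, with center in $B(1)$ and radius $t\le16$. Its numerator and denominator for $u$ differ from those for $\bar u$ by at most $Cr^{1/2}\mathcal E$. By lemma \ref{l: doubling}, the denominator for $u$ is at least $C^{-1}\min(1,t^C)\mathcal E$.

Taking $t=1$ and $R$ small shows that $\bar u$ is $\Lambda$-normalized, once the metric of $X$ is multiplied by a constant. Then $\bar N$ is bounded, and the estimate follows.
\end{proof}

A number is called dyadic if it is an integer power of $2$. We may assume that $R$ is dyadic. For a normalized map and $p\in B(1)$, define
$$\bar W(p)=\bar N(p,16)-\bar N(p,8).$$

\begin{Corollary}\label{c: I}
If $C_1$ is large enough, then the function $\cI(y,r)=N(y,r)+C_1r^{1/2}$, defined for $y\in\cZ$ and dyadic $r\le R$, has the following properties.
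\begin{enumerate}
\item It is bounded and continuous in $y$. It is non-decreasing in $r$, and tends to $\Ord(y)-1$ as $r\to0$.
\item $N(y,\rho)\le\cI(y,r)$ for all $\rho\in[r/2,r]$.
\item If $r\le R/32$ is dyadic, then in the setting of proposition \ref{p: compare},
$$\bar W(Ty)+r^{1/2}\le\cI(y,32r)-\cI(y,16r).$$
\end{enumerate}
\end{Corollary}

\begin{proof}
Proposition \ref{p: compare} with $x=y$ and the monotonicity of $\bar N$ give $N(y,\rho)\le N(y,r)+Cr^{1/2}$ for $\rho\in[r/2,r]$. Together with \eqref{e: limit of N}, this proves (1) and (2). Statement (3) is the proposition with $t=8$ and $t=16$.
\end{proof}

\section{Frequency pinching estimates}\label{s: pinching}
In this section and the next two, the map is $\Lambda$-normalized. We drop the bars, except on $\bar W$. Constants depend only on $n$ and $\Lambda$, unless other parameters are indicated.

\begin{Proposition}\label{p: pinching}
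For each $p\in B(1)$ there is a number $a_p\in[0,N(p,16)]$ with
\begin{equation}\label{e: homogeneous}
\|(y-p,a_p)\|_{B(2)}^2\le C\bar W(p).
\end{equation}
If $p,p'\in B(1)$ and $v=p'-p$, then
\begin{equation}\label{e: invariant}
\int_{B(2)}\sigma(v,v)\le C\big(\bar W(p)+\bar W(p')\big).
\end{equation}
\end{Proposition}

\begin{proof}
There is $r\in[8,16]$ with $r\partial_rN(p,r)\le\bar W(p)/\log2$. For this $r$ one has $\psi_r\ge16^{-n}$ on $B(2)$. So \eqref{e: r der} gives \eqref{e: homogeneous} with $a_p=N(p,r)$.

Put $w=\bar W(p)+\bar W(p')$ and $a=a_p-a_{p'}$. Consider the operators
$$\mathcal A=(y-p)\cdot\nabla-a_p,\qquad \mathcal B=(y-p')\cdot\nabla-a_{p'}.$$
By \eqref{e: homogeneous}, the functions $\mathcal Af$ and $\mathcal Bf$ have $L^2(B(2))$ norm at most $C\sqrt w$. Since $\mathcal A-\mathcal B=\partial_v-a$ and $\mathcal{AB}-\mathcal{BA}=\partial_v$, one has, as distributions,
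$$af=\mathcal A(\mathcal Bf)-\mathcal B(\mathcal Af)-\mathcal Af+\mathcal Bf .$$
Pair this with a fixed non-negative test function on $B(2)$ that equals $1$ on $B(1)$. This gives $|a|\int_{B(1)}f\le C\sqrt w$. Because $f\le C$ on $B(1)$ and $H(0,1)\ge1$, the integral is bounded below. Hence $|a|\le C\sqrt w$. Finally
$$(v,0)=(y-p,a_p)-(y-p',a_{p'})-(0,a),$$
and \eqref{e: invariant} follows from the triangle inequality.
\end{proof}

\section{$L^2$ approximation by planes}\label{s: planes}
The next lemma says that the frequency decays quickly if $\sigma$ is small in $n-1$ directions. Both terms on its right hand side are linear in $\sigma$, so it remains useful when the frequency is small.

\begin{Lemma}\label{l: decay}
For $z\in B(1)$, $t,\theta\in(0,1]$, and every hyperplane $V$,
$$
N(z,\theta t)\le C\theta^2N(z,t)+C\theta^{2-n}\,\frac{t^{2-n}\sigma_V(B_z(t))}{H(z,t)} .
$$
\end{Lemma}

\begin{proof}
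The only consequence of the normalization that we use is $N(z,t)\le C$. So we may rescale to $z=0$ and $t=1$. Omit the center from the notation, and let $m=\sigma_V(B(1))$.

For $r\le1$, the radial functions $\Psi_r$ and $\Psi_1$ have the same integral. Thus $\Psi_r-\Psi_1=\Delta\varphi$ for a smooth radial function $\varphi$ that vanishes outside $B(1)$ and has $|\nabla^2\varphi|\le Cr^{-n}$. Lemma \ref{l: double div} for $\sigma$ gives
\begin{equation}\label{e: D decay}
D(r)\le r^2D(1)+Cr^{2-n}m .
\end{equation}
Integrating $r\partial_rH=2D$ from $\theta$ to $1$, and using $n\ge3$, yields
$$H(1)\le H(\theta)+D(1)+C\theta^{2-n}m.$$

Lemma \ref{l: double div} for $\pi$ gives $D(1)=\frac12\int e\,\Delta\Psi_1\le C\int_{B(1)}\pi_V$. The function $\pi_V$ satisfies $0\le\pi_V\le e$ and $\Delta\pi_V=2\sigma_V\ge0$. Its spherical means are therefore non-decreasing, and between the radii $\theta/4$ and $1$ they increase by at most $C\theta^{2-n}m$. The mean at radius $\theta/4$ is at most the average of $\pi_V$ over $B(\theta/2)\setminus B(\theta/4)$, and this is at most $CH(\theta)$. It follows that
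$$H(1)\le C_2\big(H(\theta)+\theta^{2-n}m\big).$$
If $C_2\theta^{2-n}m\le H(1)/2$, then $H(\theta)\ge H(1)/(2C_2)$, and the lemma follows from \eqref{e: D decay}. Otherwise $\theta^{2-n}m/H(1)\ge1/(2C_2)$, and it follows from $N(\theta)\le N(1)\le C$.
\end{proof}

\begin{Proposition}\label{p: plane}
There is a dyadic constant $\theta_0\in(0,1)$ with the following property. Suppose $\nu>0$, and some $p\in B(1)$ satisfies $N(p,\theta_0)\ge\nu/2$ and $N(p,16)\le2\nu$. Then there is a $k$-dimensional linear subspace $P$ such that
$$
\dist(y-y',P)^2\le\frac C\nu\big(\bar W(y)+\bar W(y')\big)\qquad\text{for all }y,y'\in B(1).
$$
\end{Proposition}

\begin{proof}
Choose $\theta_0$ so that $C\theta_0^2\le1/8$ for the constant of lemma \ref{l: decay}. That lemma, with $z=p$ and $t=1$, gives $\sigma_V(B(2))\ge\nu/C$ for every hyperplane $V$. Take $V$ orthogonal to a top eigenvector of the non-negative matrix $\sigma(B(2))$. This shows that its two largest eigenvalues are at least $\nu/C$. Let $P$ be spanned by the other $k$ vectors of an orthonormal eigenbasis. Then $\nu\dist(v,P)^2\le C\int_{B(2)}\sigma(v,v)$ for all $v$, and we apply \eqref{e: invariant}.
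\end{proof}

\section{Approximate spines}\label{s: spines}

\begin{Definition}
Points $p_0,\dots,p_k$ are called $\kappa$-independent if, for each $i\ge1$, the point $p_i$ has distance at least $\kappa$ from the affine span of $p_0,\dots,p_{i-1}$.
\end{Definition}

\begin{Proposition}\label{p: spine}
Let $p_0,\dots,p_k\in B(1)$ be $\kappa$-independent, with affine span $\Pi$. Suppose that $\nu>0$, that $\nu/2\le N(p_0,16)\le2\nu$, and that $\bar W(p_i)\le\omega\nu$ for all $i$. Let $z\in B(1)$ and $\ell=\dist(z,\Pi)$. Then for $t\le1$,
\begin{equation}\label{e: on spine}
|N(z,t)-N(p_0,t)|\le C_{\kappa,t}\,(\sqrt\omega+\ell)\,\nu .
\end{equation}
If $\ell>0$, then for $\rho\le1/4$,
\begin{equation}\label{e: off spine}
N(z,\rho)\le C_\kappa\,\ell^{-2}\,\nu\,\big(\rho^{4/(n+2)}+\omega\rho^{-C}\big).
\end{equation}
\end{Proposition}

\begin{proof}
The hypotheses give $\nu\le C$ and $|\sigma|(B(2))\le CD(p_0,8)\le C\nu$. Hence $N(x,t)\le N(x,1)\le C\nu$ for all $x\in B(1)$ and $t\le1$. A vector $v$ parallel to $\Pi$ is a combination of the vectors $p_i-p_0$ with coefficients bounded by $C_\kappa|v|$. So \eqref{e: invariant} gives
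\begin{equation}\label{e: tangential}
\int_{B(2)}\sigma(v,v)\le C_\kappa\,\omega\nu\,|v|^2\qquad\text{for }v\text{ parallel to }\Pi .
\end{equation}
Write $z-p_0=v+\ell\xi$, where $v$ is parallel to $\Pi$ and $\xi$ is a unit normal to $\Pi$.

Let $v'=z-p_0$. By \eqref{e: v der}, Cauchy's inequality, and $(\partial_{v'}f)^2\le\sigma(v',v')$, one has for $x\in B(1)$
$$
|\partial_{v'}N(x,t)|^2\le C_t\,\nu\int_{B(2)}\sigma(v',v')\le C_{\kappa,t}\,(\omega+\ell^2)\nu^2 .
$$
Integration along the segment from $p_0$ to $z$ proves \eqref{e: on spine}.

For \eqref{e: off spine}, let $t\le1/2$ and $S=B_z(t)$. We have
$$(\ell\xi,0)=(y-p_0,a_{p_0})-(0,a_{p_0})-(v,0)-(y-z,0).$$
By \eqref{e: homogeneous} and \eqref{e: tangential}, this implies
$$
\ell^2\int_S\sigma(\xi,\xi)\le C_\kappa\Big(\omega\nu+\nu^2\int_Sf^2+t^2|\sigma|(S)\Big).
$$
By \eqref{e: normalized}, $\int_Sf^2\le Ct^nH(z,t)$ and $|\sigma|(S)\le Ct^{n-2}D(z,2t)\le C\nu t^{n-2}H(z,t)$. Let $V$ be the hyperplane spanned by $\xi$ and the directions of $\Pi$. Using \eqref{e: tangential} again, and $H(z,t)\ge t^C$, we obtain
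$$
\frac{t^{2-n}\sigma_V(S)}{H(z,t)}\le C_\kappa\,\ell^{-2}\nu\,(t^2+\omega t^{-C}).
$$
Now apply lemma \ref{l: decay} with $t=\rho^{n/(n+2)}$ and $\theta=\rho^{2/(n+2)}$. These values satisfy $\theta t=\rho$ and $\theta^{2-n}t^2=\theta^2$, and \eqref{e: off spine} follows.
\end{proof}

\section{Rectifiability and the Minkowski bound}\label{s: cover}
The notion of a taming function comes from \cite{Zhang}. The version below measures all errors relative to the size $\nu$ of the frequency. It also allows points far from the spine, provided that their frequency is small.

\begin{Definition}\label{d: tame}
Let $\cZ\subset\R^n$ be compact. Let $\cI(y,r)\ge0$ be defined for $y\in\cZ$ and dyadic $r\le R$. Assume it is bounded, continuous in $y$, and non-decreasing in $r$. It is called a taming function if there are a dyadic $L\ge2$ and constants $\delta_0,C>0$ such that, with
$$W(y,r)=\cI(y,Lr)-\cI(y,r/L),$$
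the following conditions hold for all $x\in\cZ$, dyadic $r\le R/L$, and $\nu>0$.
\begin{enumerate}
\item Suppose some $p\in\cZ\cap B_x(r)$ satisfies $(1-\delta_0)\nu\le\cI(p,r/L)\le\cI(p,Lr)\le\nu$. Then there is a $k$-dimensional linear subspace $P$ such that for all $y,y'\in\cZ\cap B_x(r)$,
$$\dist(y-y',P)^2\le Cr^2\big(W(y,r)+W(y',r)\big)/\nu .$$
\item For $\kappa,\eta\in(0,1)$ there is $Q\ge1$, independent of $x,r,\nu$, with the following property. Let $\omega\le1/Q$, and let $p_0,\dots,p_k\in\cZ\cap B_x(r)$ be $\kappa r$-independent points with
$$(1-1/Q)\nu\le\cI\big(p_i,\tfrac r{2L}\big)\le\cI(p_i,Lr)\le\nu,\qquad W(p_i,r)\le\omega\nu .$$
Then every $z\in\cZ\cap B_x(r)$ satisfies either $\cI(z,\frac r{2L})\ge(1-\eta)\nu$, or
$$\cI(z,\rho r)\le Q\nu\,(\rho^{1/Q}+\omega\rho^{-Q})\quad\text{for all dyadic }\rho\le1/2 .$$
\end{enumerate}
\end{Definition}

A set is called $s$-separated if its points have mutual distances at least $s$.

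\begin{Theorem}\label{thm: covering}
Let $\cI$ be a taming function. There are $\alpha,C>0$ such that for all $\epsilon>0$, all dyadic $s\le r\le R/L$ and all $x$, every $s$-separated subset of
$$\{y\in\cZ\cap B_x(r):\cI(y,s)\ge\epsilon\}$$
has at most $C\epsilon^{-\alpha}(r/s)^k$ points. Moreover, the set $\{y\in\cZ:\lim_{r\to0}\cI(y,r)\ge\epsilon\}$ is countably $k$-rectifiable.
\end{Theorem}

For a finite measure $\lambda$, define
$$\beta_\lambda^2(x,t)=t^{-k-2}\inf_\Pi\int_{B_x(t)}\dist(y,\Pi)^2\,d\lambda(y),$$
where $\Pi$ runs over affine $k$-planes. The proof uses two published theorems.

\begin{Theorem}[\cite{NV}, Theorem 3.4]\label{thm: NV}
There are $\delta_1(n),K_0(n)>0$ with the following property. Let $B_{x_i}(r_i)$ be disjoint balls in $B_x(2t)$, and let $\lambda=\sum_ir_i^k\delta_{x_i}$. If
$$\int_{B_{x'}(t')}\int_0^{t'}\beta_\lambda^2(y,\rho)\,\frac{d\rho}\rho\,d\lambda(y)\le\delta_1t'^k$$
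for every $B_{x'}(t')\subset B_x(2t)$, then $\lambda(B_x(t))\le K_0t^k$.
\end{Theorem}

\begin{Theorem}[\cite{AT}, Corollary 1.3]\label{thm: AT}
Let $S\subset\R^n$ be a Borel set with $\mathcal H^k(S)<\infty$, and let $\lambda$ be the restriction of $\mathcal H^k$ to $S$. If $\int_0^1\beta_\lambda^2(y,\rho)\,d\rho/\rho<\infty$ for $\lambda$-almost every $y$, then $S$ is countably $k$-rectifiable.
\end{Theorem}

We record two consequences of definition \ref{d: tame}. First, suppose the hypothesis of condition (1) holds, $\lambda$ is supported in $\cZ$, and $t\in(r/2,r]$. Take $\Pi=y'+P$, where $W(y',r)$ is at most the $\lambda$-average of $W(\cdot,r)$ on $B_x(t)$. This gives
\begin{equation}\label{e: beta}
\beta_\lambda^2(x,t)\le\frac{C}{\nu r^k}\int_{B_x(t)}W(y,r)\,d\lambda(y).
\end{equation}
Second, the following sum over dyadic $r$ telescopes:
\begin{equation}\label{e: telescope}
\sum_{r_1\le r\le r_2}W(y,r)\le2\log_2L\cdot\big(\cI(y,Lr_2)-\cI(y,r_1/L)\big).
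\end{equation}

\begin{proof}[Proof of theorem \ref{thm: covering}]
{\bf Step 1.} We claim that there are $\eta\in(0,1)$ and $K_1=K_1(n)$ with the following property. Let $r_0\le R/L$ be dyadic. Take finitely many points $x_i\in\cZ$ in a ball of radius $r_0$, and dyadic radii $t_i\le r_0$, such that $|x_i-x_j|\ge\max(t_i,t_j)$ for $i\ne j$ and
$$(1-\eta)\nu\le\cI(x_i,t_i/L)\le\cI(x_i,Lr_0)\le\nu .$$
Then
\begin{equation}\label{e: packing}
\sum_it_i^k\le K_1r_0^k .
\end{equation}

Rescale so that $r_0=1$, and assume $\eta\le\delta_0$. Let $\lambda=\sum_it_i^k\delta_{x_i}$, and let $\Theta$ be the supremum of $t^{-k}\lambda(B_{x_i}(t))$ over all $i$ and all $t\in[t_i,1]$. It is finite. For $t\le1$, the atoms with $t_j\le t$ in any ball of radius $3t$ have mass at most $C(n)\Theta t^k$, because they can be covered by $C(n)$ balls of radius $t$ centered at such atoms.

Fix $i$ and $t\in[t_i,1/4]$, and let $\lambda'$ be the restriction of $\lambda$ to $B_{x_i}(t)$. Its atoms have $t_j\le t$. If $y$ is an atom and $\beta_{\lambda'}(y,\rho)\neq0$, then $B_y(\rho)$ contains another atom, so every atom in $B_y(\rho)$ has $t_j<\rho$. In that case \eqref{e: beta} applies. Let $B_{x'}(t')\subset B_{x_i}(2t)$. Exchanging the order of summation and using \eqref{e: telescope}, we get
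\begin{align*}
\int_{B_{x'}(t')}\int_0^{t'}\beta_{\lambda'}^2(y,\rho)\frac{d\rho}\rho\,d\lambda'(y)
&\le C\sum_{x_j\in B_{x'}(3t')}t_j^k\sum_{t_j\le r<2t'}\frac{\lambda(B_{x_j}(r))}{r^k}\,\frac{W(x_j,r)}\nu\\
&\le C\eta\,\Theta^2\,t'^k .
\end{align*}
For $a\in(0,1]$ the balls $B_{x_j}(at_j/2)$ are disjoint, and their associated measure is $(a/2)^k\lambda'$. For this measure the double integral is multiplied by $(a/2)^{2k}$. Take the largest $a\le1$ with $a^{2k}C\eta\Theta^2\le\delta_1$. Theorem \ref{thm: NV} then gives
$$\lambda(B_{x_i}(t))\le C(n)\,(1+C\sqrt\eta\,\Theta)\,t^k .$$
A bound with this square-root dependence appears in \cite{Mis}.

There are at most $C(n)$ atoms with $t_j>1/4$, and the others can be covered by $C(n)$ balls of radius $1/4$ centered at such atoms. So both $\Theta$ and the total mass of $\lambda$ are at most $C(n)(1+C\sqrt\eta\,\Theta)$. Choosing $\eta$ small proves \eqref{e: packing}.

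\medskip
{\bf Step 2.} The constants are chosen in the following order. Take $\eta$ and $K_1$ from step 1, and put $\theta=1/(4K_1)$. Take a dyadic $\kappa$ that is small in terms of $\theta$ and $n$. Let $Q$ be given by condition (2) for $\kappa$ and $\eta$. Take $\delta\le\min\{\eta,\kappa,1/Q,1/(2L^2)\}$ small in terms of all these constants. Finally, take $\alpha\ge2Q(Q+3)$ large in terms of $\delta$. In steps 2 to 4, $C$ does not depend on $\delta$ or $\alpha$.

Let $S_0\subset\cZ$ be a nonempty $s$-separated set on which $\cI(\cdot,s)\ge\epsilon$. In the spirit of \cite{Log}, we maximize a ratio that contains a large power of the frequency. Let $K$ be the maximum of
$$\frac{s^k\,\#S}{r^k\,\max_{y\in S}\cI(y,Lr)^\alpha}$$
over dyadic $r\in[s,R/L]$ and nonempty subsets $S\subset S_0$ that lie in a ball of radius $r$. Since $\cI$ is bounded, the first statement of the theorem follows once $K\epsilon^\alpha$ is bounded by a constant depending only on $\cI$.

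Suppose the maximum is attained at $(S,r_0)$, and put $\nu=\max_S\cI(\cdot,Lr_0)\ge\epsilon$. If $r_0<s/\delta$, then $K\epsilon^\alpha\le\#S\le C\delta^{-n}$, and we are done. So assume $r_0\ge s/\delta$.

Let $m$ be the measure on $S$ that gives each point the mass $s^k/(K\nu^\alpha)$. Then $m(S)=r_0^k$. Let $S'\subset S$ lie in a ball of dyadic radius $r\in[s,r_0]$. By the maximality of $K$,
\begin{equation}\label{e: upper}
m(S')\le\big(\max_{S'}\cI(\cdot,Lr)/\nu\big)^\alpha r^k\le r^k .
\end{equation}
Let $\rho\le1$ be dyadic with $\rho r\ge Ls$. Covering the ball by $C\rho^{-n}$ balls of radius $\rho r/L$ gives
\begin{equation}\label{e: low frequency}
m(S')\le C\rho^{-2}\big(\max_{S'}\cI(\cdot,\rho r)/\nu\big)^\alpha r^k .
\end{equation}

\medskip
{\bf Step 3.} Let $r_j=2^{-j}r_0$, and let $J$ be the largest index with $r_J\ge s/\delta$. Define
$$G_j=\{y\in S:\cI(y,r_j/L)\ge(1-\delta)\nu\}.$$
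By \eqref{e: low frequency}, if $\alpha$ is large, then for $j<J$ and every ball $B$ of radius $r_j$,
\begin{equation}\label{e: G}
m(S\setminus G_0)\le r_0^k/4,\qquad m(B\setminus G_{j+1})\le\theta r_j^k/4 .
\end{equation}

We construct sets $A_0\supset A_1\supset\cdots\supset A_J$, starting from $A_0=G_0$. Given $A_j$, choose a maximal $r_j$-separated subset of it. The balls of radius $r_j$ centered at these points cover $A_j$, and their overlap is bounded by $C(n)$. Call such a ball $B$ light if $m(B)\le\theta r_j^k$, and heavy otherwise. For $j<J$, split the points of $A_j$ that lie in no light ball of level $j$ into two sets. Those with $\cI(y,r_{j+1}/L)\ge(1-\eta)\nu$ form $A_{j+1}$, and the rest form $R_j$. The set $R_j$ is covered by the heavy balls of level $j$.

A ball of level $J$ has mass at most $C\delta^{-2}r_J^k/(K\epsilon^\alpha)$. If one of these balls is heavy, then $K\epsilon^\alpha\le C\delta^{-2}$, and we are done. Suppose then that they are all light. In this case $G_0$ is covered by the light balls of all levels together with the sets $R_j$.

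A center chosen at a later level lies outside all earlier light balls. So the centers and radii of the light balls satisfy the hypotheses of step 1. Their union therefore has mass at most $\theta K_1r_0^k=r_0^k/4$. The next step shows that
\begin{equation}\label{e: removed}
\sum_{j<J}m(R_j)\le r_0^k/4 .
\end{equation}
Together with \eqref{e: G}, this gives $m(S)\le\frac34r_0^k$. That is a contradiction, so the bound on $K\epsilon^\alpha$ follows.

\medskip
{\bf Step 4.} We prove \eqref{e: removed}. Let $B$ be a heavy ball of level $j<J$, and set
$$\omega_B=\frac4{\theta r_j^k}\int_{B\cap G_{j+1}}\frac{W(y,r_j)}\nu\,dm(y),\qquad\omega=\min(\omega_B,\delta).$$
Every point of $G_{j+1}$ has $W(y,r_j)\le\delta\nu$. By \eqref{e: G} and Chebyshev's inequality, the points of $B\cap G_{j+1}$ with $W(y,r_j)\le\omega\nu$ have mass at least $\theta r_j^k/2$.

Among these points there are $k+1$ that are $\kappa r_j$-independent. Otherwise, choosing points one at a time shows that they all lie within $\kappa r_j$ of a $(k-1)$-plane. They could then be covered by $C(n)\kappa^{1-k}$ balls of radius $\kappa r_j$, and by \eqref{e: upper} their mass would be at most $C(n)\kappa r_j^k<\theta r_j^k/2$.

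Apply condition (2) to these $k+1$ points. Each $z\in R_j\cap B$ fails the first alternative, so it satisfies the second. Let $\rho$ be the smallest dyadic number that is at least $\max(\omega^{1/(Q+1)},Ls/r_j)$. Since $\omega\le\delta$ and $s/r_j\le\delta$, the number $\rho$ is small when $\delta$ is small. Hence
$$\cI(z,\rho r_j)\le2Q\rho^{1/Q}\nu\le\rho^{1/(2Q)}\nu .$$
By \eqref{e: low frequency} and $\alpha\ge2Q(Q+3)$,
$$m(R_j\cap B)\le C\rho^{Q+1}r_j^k\le C\big(\omega_B+s/r_j\big)r_j^k .$$

Now sum over the heavy balls of all levels. Bounded overlap and \eqref{e: telescope} give
$$\sum_B\omega_Br_j^k\le C\int\sum_{j:\,y\in G_{j+1}}\frac{W(y,r_j)}\nu\,dm(y)\le C\delta r_0^k .$$
The heavy balls of one level satisfy $\sum r_j^k\le Cm(S)/\theta\le Cr_0^k$, and $\sum_{j<J}s/r_j\le\delta$. So $\sum_jm(R_j)\le C\delta r_0^k$. This proves \eqref{e: removed} when $\delta$ is small.

\medskip
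{\bf Step 5.} It remains to prove rectifiability. The set $\cZ_\epsilon=\{\lim_{r\to0}\cI(\cdot,r)\ge\epsilon\}$ is compact. Let $\lambda$ be the restriction of $\mathcal H^k$ to it. Letting $s\to0$ in the first statement shows that $\lambda$ is finite and that $\lambda(B_x(r))\le C_\epsilon r^k$ for $r\le R/L$.

Let $x\in\cZ_\epsilon$, let $r\le R/L$ be dyadic, and let $t\in(r/2,r]$. We claim that
$$\beta_\lambda^2(x,t)\le C_\epsilon\,r^{-k}\int_{B_x(r)}W(y,r)\,d\lambda(y).$$
If some $p\in\cZ_\epsilon\cap B_x(r)$ has $W(p,r)\le\delta_0\cI(p,Lr)$, this is \eqref{e: beta} with $\nu=\cI(p,Lr)\ge\epsilon$. Otherwise $W(\cdot,r)>\delta_0\epsilon$ on $\cZ_\epsilon\cap B_x(r)$, and the claim is trivial. By Fubini's theorem and \eqref{e: telescope},
$$\int\int_0^{R/L}\beta_\lambda^2(x,t)\,\frac{dt}t\,d\lambda(x)\le C_\epsilon\int\sum_rW(y,r)\,d\lambda(y)<\infty .$$
Theorem \ref{thm: AT} now shows that $\cZ_\epsilon$ is countably $k$-rectifiable.
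\end{proof}

\begin{proof}[Proof of theorem \ref{thm: main}]
Let $\cZ$ be a closed coordinate ball as in section \ref{s: compare}, and let $\cI$ be given by corollary \ref{c: I}. We check that $\cI$ is a taming function with $L=\max(32,1/\theta_0)$.

Fix $x$ and $r$, and let $T$ and $\bar u$ be given by proposition \ref{p: compare}. By corollary \ref{c: I}, every $y\in\cZ\cap B_x(r)$ satisfies
\begin{equation}\label{e: W dominates}
\bar W(Ty)+r^{1/2}\le W(y,r).
\end{equation}
For dyadic $t\le16$, proposition \ref{p: compare} also gives
\begin{equation}\label{e: I close}
|\cI(y,2rt)-\bar N(Ty,t)|\le Cr^{1/2}(1+t^{-C}).
\end{equation}

Let $p$ be as in condition (1). Then $r^{1/2}\le\delta_0\nu$ by \eqref{e: W dominates}. If $\delta_0$ is small, \eqref{e: I close} gives $\bar N(Tp,\theta_0)\ge\nu/2$ and $\bar N(Tp,16)\le2\nu$. Proposition \ref{p: plane} and \eqref{e: W dominates} then prove condition (1).

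Let $p_i$ be as in condition (2), with $1/Q\le\delta_0$. The points $Tp_i$ are $\kappa/4$-independent, and \eqref{e: W dominates} gives $\bar W(Tp_i)\le\omega\nu$ and $r^{1/2}\le\omega\nu$. As above, $\nu/2\le\bar N(Tp_0,16)\le2\nu$. So proposition \ref{p: spine} applies. Let $\ell$ be the distance from $Tz$ to the affine span of the $Tp_i$. By \eqref{e: on spine} with $t=1/(4L)$ and \eqref{e: I close},
$$\cI\big(z,\tfrac r{2L}\big)\ge\big(1-1/Q-C_\kappa(Q^{-1/2}+\ell)\big)\nu .$$
If $\ell\le\eta/(2C_\kappa)$ and $Q$ is large, this is the first alternative. If $\ell>\eta/(2C_\kappa)$, then \eqref{e: off spine} and \eqref{e: I close} at the radius $\rho/2$ give the second alternative, for $Q$ large. Thus $\cI$ is a taming function.

Since $\cI(y,r)$ decreases to $\Ord(y)-1$ as $r\to0$, theorem \ref{thm: covering} shows that $Z_\epsilon\cap\cZ$ is countably $(n-2)$-rectifiable. It also shows that, for small dyadic $s$, a maximal $s$-separated subset of $Z_\epsilon\cap\cZ$ has at most $C\epsilon^{-\alpha}s^{2-n}$ points. Hence the $s$-neighborhood of $Z_\epsilon\cap\cZ$ has volume at most $C\epsilon^{-\alpha}s^2$. Finitely many sets $\cZ$ cover $A$, countably many cover $M$, and $Z=\bigcup_jZ_{1/j}$. The theorem follows.
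\end{proof}

\begin{proof}[Proof of theorem \ref{thm: critical}]
Let $y\in\cZ$. By the definition of $N$ and corollary \ref{c: I}, for $r\le R$,
$$\log\frac{H(y,R)}{H(y,r)}=2\int_r^RN(y,\rho)\,\frac{d\rho}\rho\le2\log2\sum_{2^{-j}\le R}\cI(y,2^{-j}).$$
Since $H(y,r)\le r^{-n}E(y,r)$, the series diverges at every critical point. So a critical point in $\cZ$ belongs to
$$S_j=\{y\in\cZ:\cI(y,2^{-j})\ge j^{-2}\}$$
for infinitely many $j$. By theorem \ref{thm: covering}, for large $j$ the set $S_j$ is covered by $Cj^{2\alpha}2^{j(n-2)}$ balls of radius $2^{-j}$. For every $\gamma>0$ the series $\sum_jj^{2\alpha}2^{-j\gamma}$ converges. Therefore the critical set has zero $\mathcal H^{n-2+\gamma}$ measure for every $\gamma>0$.
\end{proof}

\end{document}
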